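\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill$\square$\medskip}

\title{\bf Holmgren's Uniqueness Theorem without Analyticity\\ for Operators with Hidden Symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\addtocounter{section}{-1}

\begin{abstract}
We prove that a linear differential operator of any order with $C^\infty$ coefficients has the unique continuation property across every non-characteristic hypersurface, provided that it commutes with a real elliptic operator of second order. For wave and ultrahyperbolic operators the commuting operator may have any order. This settles the unique continuation problem for waves on warped product cosmological spacetimes in which neither the scale factor nor the spatial metric is analytic.
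\end{abstract}

\section{Introduction and Statement of Results}

This paper shows that the analyticity of the coefficients in Holmgren's uniqueness theorem can be replaced by the existence of commuting differential operators, and applies this to wave equations with time-dependent coefficients.

Consider a generalized Robertson--Walker spacetime, that is, a product $I\times M$ with the metric $-dt^2+a(t)^2g$, where $(M,g)$ is a Riemannian manifold of dimension $n$. A scalar field of mass $m_0$ obeys the equation
\begin{equation}\label{KG}
u_{tt}+n\frac{a'(t)}{a(t)}u_t-\frac{1}{a(t)^2}\Delta_gu+m_0^2u=0 .
\end{equation}
Equations of the same kind describe waves in an inhomogeneous medium which is modulated uniformly in time. An observer records $u$ near a world line and asks in which region the field is thereby determined. The local form of the question is whether a solution vanishing on one side of a timelike hypersurface must vanish near it. This property underlies approximate controllability and the boundary control method \cite{LL}, and it is the classical counterpart of the timelike tube theorem of quantum field theory \cite{St,SW}.

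Unless otherwise stated, all operators below are linear scalar differential operators with complex $C^\infty$ coefficients. Let $P$ have order $\mu\ge1$ and principal symbol $p$, with the convention $D=-i\partial$. Let
\[
S=\{\varphi=0\},\qquad \varphi\in C^2\ \mbox{real},\qquad \varphi(x_0)=0,\qquad \nu:=d\varphi(x_0)\ne0 ,
\]
be a hypersurface through $x_0\in\R^N$. It is {\it non-characteristic} at $x_0$ if $p(x_0,\nu)\neq0$. We say that {\it unique continuation holds across $S$ at $x_0$} if every distribution $u$ which solves $Pu=0$ near $x_0$ and vanishes for $\varphi>0$ vanishes in a neighborhood of $x_0$.

By the theorem of Holmgren and John \cite{Jo}, \cite[Ch.~5]{Ho63}, this is true for every non-characteristic $S$ if the coefficients are analytic. For smooth coefficients one has the theorems of Calder\'on \cite{Ca} and H\"ormander \cite[Ch.~8]{Ho63}. For the wave operator they impose a convexity condition on the light rays tangent to $S$, which fails already for a timelike plane in Minkowski space of dimension at least three. The more recent Carleman estimates for smooth time-dependent coefficients \cite{Sh,AFO} and for ultrahyperbolic equations \cite{Je} also rest on special geometric configurations.

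Following work of Robbiano \cite{Ro}, Tataru \cite{Ta95} removed the convexity condition for wave operators with time-independent coefficients. Robbiano and Zuily \cite{RZ}, H\"ormander \cite{Ho97} and Tataru \cite{Ta99} extended this to operators which are analytic in a group of the variables. Their results apply to (\ref{KG}) when $a$ is analytic, and also when $g$ is flat.

Some hypothesis beyond smoothness is necessary. Alinhac and Baouendi \cite{AB} found a smooth complex potential $V(t,x)$ for which $\partial_t^2-\Delta+V$ has no unique continuation across a timelike plane. Liao, L\"u and Zhang \cite{LLZ} have recently obtained a real potential with this property. They also constructed nonzero waves vanishing on a set which satisfies the geometric control condition; see also \cite{Inv}. To the best of our knowledge, it was not known whether unique continuation across all timelike hypersurfaces holds for (\ref{KG}) with smooth $a$ and $g$, or even for the operator
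\begin{equation}\label{sep}
\partial_t^2-\Delta+V_0(t)+V_1(x),\qquad V_0,V_1\in C^\infty .
\end{equation}

In general these operators are analytic in none of their variables. They do, however, commute with certain operators of second order, and we show that this is enough. We call a differential operator $Q$ a {\it symmetry} of $P$ if
\[
PQ=\widetilde QP\qquad\mbox{for some differential operator }\widetilde Q .
\]
Every operator commuting with $P$ is a symmetry. For a wave operator, the principal symbols of symmetries of order at least two are conformal Killing tensors, and such symmetries are often called hidden. Our first result allows symmetries of any order.

\begin{theorem}\label{T1}
Let $Q_1,\dots,Q_k$, $k\ge0$, be symmetries of $P$ near $x_0$, of positive orders and with real principal symbols $q_1,\dots,q_k$. Suppose that
\begin{equation}\label{joint}
p(x_0,\xi)=q_1(x_0,\xi)=\dots=q_k(x_0,\xi)=0,\quad \xi\in\R^N\qquad\Longrightarrow\qquad \xi=0 .
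\end{equation}
Let $S$ be non-characteristic at $x_0$, and suppose that for every $\xi\in\R^N$ the non-real roots of the polynomial $z\mapsto p(x_0,\xi+z\nu)$ are simple. Then unique continuation holds across $S$ at $x_0$.
\end{theorem}

Nothing is assumed about the real roots, and thus about the rays tangent to $S$. The non-real roots of a real quadratic polynomial are always simple, so we obtain the following statement.

\begin{corollary}\label{C1}
Let $P$ be of second order with a real principal symbol of any signature, and let it have symmetries as in Theorem~\ref{T1} which satisfy (\ref{joint}). Then unique continuation holds across every hypersurface which is non-characteristic at $x_0$.
\end{corollary}

For a time-independent wave operator one takes $Q_1=D_t$ and recovers Tataru's theorem for smooth coefficients. If $P$ has an elliptic symmetry of second order, then the condition on the roots can be dropped as well, and the full conclusion of Holmgren's theorem holds.

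\begin{theorem}\label{T2}
Let $P$ be an operator of any order. Suppose that near $x_0$ it has a symmetry of second order whose principal symbol is real and positive definite. Then unique continuation holds across every hypersurface which is non-characteristic at $x_0$.
\end{theorem}

Here the characteristics of $P$ may have arbitrary multiplicity. Holmgren's theorem for constant coefficients is the case of the symmetry $-\Delta$. An operator with variable analytic coefficients need not have suitable symmetries, so our theorems complement those of \cite{Jo,RZ,Ho97,Ta99} and do not contain them.

Two natural weakenings of the hypotheses are impossible. First, it is not enough that the principal symbols Poisson commute: in the examples of \cite{AB,LLZ} the principal symbol has constant coefficients. Second, Pli\'s \cite{Pl} constructed a smooth elliptic operator $P$ of fourth order with a nonzero compactly supported null solution. It satisfies (\ref{joint}) with $k=0$ and has the elliptic symmetry $P^*P$. Hence the condition on the roots cannot be omitted from Theorem~\ref{T1}, nor the restriction on the order from Theorem~\ref{T2}.

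We next list some classes of operators to which the theorems apply. By an operator of {\it Laplace type} on $(M,g)$ we mean a second order operator with the principal symbol $|\xi|_g^2$. Its lower order terms are arbitrary.

\begin{corollary}\label{C2}
Let $A_j$ be an operator of Laplace type on a smooth Riemannian manifold $M_j$, $j=1,\dots,k$, and let $M=M_1\times\dots\times M_k$. Unique continuation holds across every non-characteristic $C^2$ hypersurface for each of the following operators:
\begin{enumerate}
\item[{\rm(i)}] $\partial_t^2+b(t)\partial_t+V(t)+\sum_jc_j(t)A_j$ on $I\times M$, where $b,V,c_j\in C^\infty(I)$ and the $c_j$ are real;
\item[{\rm(ii)}] $F(D_y,A_1,\dots,A_k)$ on $\R^l_y\times M$, where $l\ge0$ and $F$ is any nonconstant complex polynomial;
\item[{\rm(iii)}] the St\"ackel operators $H_i=\sum_j(\Phi^{-1})_{ij}A_j$ on $M$, where $\Phi$ is a smooth real invertible $k\times k$ matrix whose $j$-th row depends only on the point of $M_j$.
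\end{enumerate}
\end{corollary}

Part (i) covers (\ref{KG}), (\ref{sep}), the Klein--Gordon equation of every multiply warped metric $-dt^2+\sum a_j(t)^2g_j$, and equations of Tricomi type. Part (ii) covers the ultrahyperbolic operator $\Delta_{g_1}-\Delta_{g_2}$ for any two smooth metrics.

For a single scale factor we obtain a global result which requires no regularity in time. Let $I=(t_1,t_2)$ be a bounded interval, let $\rho,\sigma,V\in L^\infty(I)$ be real, and let $\rho,\sigma$ have positive lower bounds. Consider the equation
\begin{equation}\label{rough}
(\rho(t)u_t)_t+\sigma(t)Au+V(t)u=0
\end{equation}
and the conformal time $\eta(t)=\int_{t_1}^t\sqrt{\sigma/\rho}\,dt'$. Equation (\ref{KG}) corresponds to $A=-\Delta_g$, $\rho=a^n$, $\sigma=a^{n-2}$, $V=m_0^2a^n$.

\begin{theorem}\label{T3}
Let $A$ be of Laplace type on a smooth Riemannian manifold $(M,g)$, and let $\omega\subset M$ be open. Suppose that $u,u_t\in L^2_{loc}(I\times M)$, that $u$ solves (\ref{rough}), and that $u=0$ on $I\times\omega$. Then $u=0$ almost everywhere in the double cone
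\[
\big\{(t,x)\in I\times M\,;\ \dist_g(x,\omega)<\min\{\eta(t)-\eta(t_1),\ \eta(t_2)-\eta(t)\}\big\}.
\]
\end{theorem}

In conformal time this is the same region as in Tataru's theorem for the static equation.

Tataru's proof regularizes the solution by a Gaussian in the analytic variables. We use instead the heat semigroup $e^{-sE}$ of an elliptic symmetry $E$, which preserves the equation up to an exponentially small error. We conjugate this semigroup with an exponential weight, as in Davies' method for heat kernel bounds \cite{Da}. H\"ormander's commutator and convexification argument \cite[Ch.~8]{Ho63} shows that the equation $Pu=0$ excludes the frequencies at which the conjugated semigroup could grow. The weighted solution therefore decays in $s$, and this gives Theorem~\ref{T1}. Under the hypotheses of Theorem~\ref{T2} we get only a small improvement of the Gaussian bound. Kannai's formula \cite{Ka}, which represents the heat flow as an integral of solutions of a wave equation, turns this improvement into a contradiction.

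In Section~\ref{S1} we construct $E$ and estimate its heat flow. Section~\ref{S2} contains the weighted estimate on which both local theorems rest. Theorem~\ref{T1} is proved in Section~\ref{S3}, and Theorem~\ref{T2} in Section~\ref{S4}. In Section~\ref{S5} we derive Corollary~\ref{C2}. Section~\ref{S6} contains the proof of Theorem~\ref{T3} and a statement on observability for the operator (\ref{sep}).

\section{The Heat Flow of an Elliptic Symmetry}\label{S1}

In Sections~\ref{S1}--\ref{S4} we take $x_0=0$ and argue by contradiction. Thus $u$ is a distribution near the origin with
\[
Pu=0,\qquad \supp u\subset\{\varphi\le0\},\qquad 0\in\supp u .
\]
We write $B_r=\{|x|<r\}$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. The scalar product and the norm of $L^2(\R^N)$ are denoted by $(\cdot,\cdot)$ and $\|\cdot\|$. The positive constants $C,c,L$ may change from line to line.

\begin{lemma}\label{LE}
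Under the hypotheses of Theorem~\ref{T1} or Theorem~\ref{T2} there are operators $E,\widetilde E$ of order $2m$ near the origin, with a common principal symbol $e$, such that
\[
PE=\widetilde EP,\qquad e(x,\xi)\ge c|\xi|^{2m}.
\]
One can take $m\ge\mu$ in the first case and $m=1$ in the second.
\end{lemma}

\pf In the second case $E$ is the given symmetry. For the first case, note that sums and products of symmetries are symmetries, and that $P^*P$ is a symmetry because $P(P^*P)=(PP^*)P$. Let $m$ be a common multiple of $\mu$ and of the orders $m_j$ of the $Q_j$, and set
\[
E=(P^*P)^{m/\mu}+\sum_jQ_j^{2m/m_j}.
\]
Then $e=|p|^{2m/\mu}+\sum_jq_j^{2m/m_j}$, and (\ref{joint}) gives the lower bound for $x$ near $0$.

For such $x$ the polynomial $p(x,\cdot)$ is not zero, since $p(0,\nu)\ne0$. Compare the terms of highest order in $PE=\widetilde EP$ and cancel $p$. It follows that $\widetilde E$ has order $2m$ and principal symbol $e$. \epf

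Choose $\zeta\in C_0^\infty$ with small support, such that $0\le\zeta\le1$ and $\zeta=1$ on $B_R$ for some $R>0$. We replace
\[
u,\ P,\ E,\ \widetilde E\qquad\mbox{by}\qquad \zeta u,\quad \zeta P,\quad \zeta E+(1-\zeta)(-\Delta)^m,\quad \zeta\widetilde E+(1-\zeta)(-\Delta)^m
\]
and keep the old notation. Now $u\in H^{-\ell}(\R^N)$ for some integer $\ell\ge0$. The operators $E,\widetilde E$ are uniformly elliptic on $\R^N$ and have constant coefficients outside a compact set. Both $Pu$ and the coefficients of
\[
G:=PE-\widetilde EP
\]
vanish in $B_R$.

We use the following classical facts on parabolic equations. The semigroup $e^{-sE}$ is strongly continuous in every Sobolev space $H^j(\R^N)$. Its kernel $\Gamma$ satisfies, for $0<s\le1$ and all multi-indices $\alpha,\beta$,
\begin{equation}\label{kernel}
|\partial_x^\alpha\partial_y^\beta\Gamma(s,x,y)|\le Cs^{-\frac{N+|\alpha|+|\beta|}{2m}}\exp\Big(-c\big(|x-y|^{2m}/s\big)^{\frac1{2m-1}}\Big),
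\end{equation}
where $C,c$ depend on $\alpha,\beta$; see \cite[Ch.~9]{Fr}. The same facts, and hence the next lemma, hold for $\widetilde E$.

\begin{lemma}\label{LG}
Let $j\ge0$ be an integer and $\alpha$ a multi-index. There are $C,c,L$ such that for $f\in H^{-j}(\R^N)$, $0<s\le1$ and $d=\dist(x,\supp f)$,
\[
|\partial^\alpha e^{-sE}f(x)|\le Cs^{-L}\exp\Big(-c\big(d^{2m}/s\big)^{\frac1{2m-1}}\Big)\|f\|_{H^{-j}} .
\]
\end{lemma}

\pf We have to estimate the pairing of $f$ with $\partial_x^\alpha\Gamma(s,x,\cdot)$. By (\ref{kernel}) the $H^j$ norm of this function is at most $Cs^{-L}$, which suffices if $d^{2m}\le s$.

If $d^{2m}>s$, we multiply it by $1-\theta((y-x)/d)$, where $\theta\in C_0^\infty(B_1)$ and $\theta=1$ on $B_{1/2}$. The pairing does not change. The derivatives of the new factor are bounded by powers of $1/s$, and $|x-y|\ge d/2$ on its support. One half of the exponent in (\ref{kernel}) gives the stated decay, and the other half controls the integral in $y$. \epf

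We set
\[
U(s)=e^{-sE}u .
\]
This function is smooth for $s>0$, and $U(s)\to u$ in $H^{-\ell}$ as $s\to0$. Near the origin it almost solves the equation.

\begin{lemma}\label{LP}
For $|x|\le R/2$ and $0<s\le1$ one has $|PU(s,x)|\le C\exp\big(-cs^{-1/(2m-1)}\big)$.
\end{lemma}

\pf We have $(\partial_s+\widetilde E)PU=-GU$, and therefore
\[
PU(s)=e^{-s\widetilde E}Pu-\int_0^se^{-(s-s')\widetilde E}\,GU(s')\,ds' .
\]
The distributions $Pu$ and $GU(s')$, $0\le s'\le1$, are bounded in $H^{-\ell-2m-\mu}$ and vanish in $B_R$. Apply Lemma~\ref{LG} with $d\ge R/2$. The negative powers of $s$ and $s-s'$ are absorbed by decreasing $c$. \epf

\section{The Weighted Estimate}\label{S2}

For $\lambda\ge0$ let $\psi\in C_0^\infty(\R^N)$ be a real function which near the origin is given by
\begin{equation}\label{psi}
\psi(x)=\nu\cdot x+\tfrac12\varphi''(0)x\cdot x+\lambda(\nu\cdot x)^2-2|x|^2 .
\end{equation}
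By Taylor's formula $\psi=\varphi(1+\lambda\varphi)-2|x|^2+o(|x|^2)$. Hence
\begin{equation}\label{psisupp}
\psi(y)\le-|y|^2\qquad\mbox{for all $y\in\supp u$ close to }0 .
\end{equation}
For $\tau\ge1$ we denote $E_\tau=e^{\tau\psi}Ee^{-\tau\psi}$ and $P_\tau=e^{\tau\psi}Pe^{-\tau\psi}$.

\begin{proposition}\label{PW}
Let $\lambda\ge0$ and $\gamma\in\R$ be fixed. Suppose that for some $r>0$ and all large $\tau$,
\begin{equation}\label{coer}
\tau^{-2m}\re(E_\tau v,v)+\|P_\tau v\|^2\ge\gamma\|v\|^2\qquad\mbox{for all}\quad v\in C_0^\infty(B_r).
\end{equation}
Then, after decreasing $r$, there are $\kappa,C,L>0$ such that for all large $\tau$
\begin{equation}\label{decay}
\|e^{\tau\psi}U(s)\|_{L^2(B_{r/2})}\le C\tau^Le^{-\gamma\tau^{2m}s},\qquad \tau^{-2m}\le s\le\kappa\tau^{1-2m}.
\end{equation}
\end{proposition}

\pf We may assume that $r\le\min\{R,1\}/2$ and that (\ref{psisupp}) holds in $B_{2r}$. The number $\kappa\in(0,1)$ will be decreased several times, and $s$ always lies in the interval indicated in (\ref{decay}).

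Let $x\in B_r$, let $d=\dist(x,\supp u)$, and let $y\in\supp u$ be a nearest point. Since $0\in\supp u$, we have $d\le|x|$. Thus $y\in B_{2r}$ and $|y|^2\ge(|x|-d)^2\ge|x|^2-d$. With $b=1+\sup|\nabla\psi|$ we obtain from (\ref{psisupp})
\begin{equation}\label{geom}
\psi(x)\le bd-|x|^2 .
\end{equation}
Young's inequality with the exponents $2m/(2m-1)$ and $2m$ gives
\[
b\tau d\le c\big(d^{2m}/s\big)^{\frac1{2m-1}}+C_1\tau^{2m}s ,
\]
where $c$ is the constant of Lemma~\ref{LG}, chosen to serve for all $|\alpha|\le2m+\mu$. That lemma, (\ref{geom}) and the bound $1/s\le\tau^{2m}$ imply
\begin{equation}\label{apriori}
e^{\tau\psi(x)}|\partial^\alpha U(s,x)|\le C\tau^L\exp\big(C_1\tau^{2m}s-\tau|x|^2\big),\qquad x\in B_r,\quad|\alpha|\le2m+\mu .
\end{equation}

Take $\chi\in C_0^\infty(B_r)$ with $\chi=1$ on $B_{r/2}$, and put $v(s)=e^{\tau\psi}\chi U(s)$. Then
\[
\partial_sv+E_\tau v=F_1:=e^{\tau\psi}[E,\chi]U,\qquad P_\tau v=F_2:=e^{\tau\psi}[P,\chi]U+e^{\tau\psi}\chi PU .
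\]
The commutators are supported in $|x|\ge r/2$. If $C_1\kappa\le r^2/8$, then by (\ref{apriori}) their contributions are $O(\tau^Le^{-\tau r^2/8})$. By (\ref{geom}) and Lemma~\ref{LP} the remaining term is bounded by $C\exp(b\tau-c\kappa^{-1/(2m-1)}\tau)$, which is $O(e^{-\tau})$ if $\kappa$ is small. Hence
\[
\|F_1\|+\|F_2\|\le Ce^{-\delta\tau},\qquad\delta=r^2/10 .
\]

For $Y(s)=\|v(s)\|^2$ the hypothesis (\ref{coer}) now yields
\[
Y'=-2\re(E_\tau v,v)+2\re(F_1,v)\le(1-2\gamma\tau^{2m})Y+C\tau^{2m}e^{-2\delta\tau}.
\]
We require also that $|\gamma|\kappa\le\delta$. Since $\tau^{2m}s\le\kappa\tau$, it follows that
\[
\frac{d}{ds}\Big(e^{(2\gamma\tau^{2m}-1)s}\,Y(s)\Big)\le C\tau^{2m}.
\]
At $s=\tau^{-2m}$ we have $Y\le C\tau^{2L}$ by (\ref{apriori}). Integration from this point gives (\ref{decay}), because $s\le1$. \epf

To verify (\ref{coer}) we put $h=1/\tau$ and introduce the semiclassical differential operators
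\[
{\mathcal E}=h^{2m}E_\tau,\qquad{\mathcal P}=h^\mu P_\tau .
\]
Since $e^{\tau\psi}hD_je^{-\tau\psi}=hD_j+i\partial_j\psi$, their principal symbols are
\[
e_\psi(x,\xi)=e(x,\xi+i\nabla\psi(x)),\qquad p_\psi(x,\xi)=p(x,\xi+i\nabla\psi(x)).
\]
We need the semiclassical G\aa rding inequality \cite[Sec.~2]{LRL} in the following form.

\medskip
\noindent(G) {\it Let ${\mathcal A}$ be a semiclassical pseudodifferential operator of order $2m$ whose principal symbol ${\mathfrak a}$ satisfies $\re{\mathfrak a}(0,\xi)\ge c\langle\xi\rangle^{2m}$ for all $\xi\in\R^N$. Then there is $r>0$ such that $\re({\mathcal A}v,v)\ge0$ for all $v\in C_0^\infty(B_r)$ and all small $h$.}
\medskip

\noindent It is enough to assume the lower bound at $x=0$. Indeed, $|\partial_x{\mathfrak a}|\le C\langle\xi\rangle^{2m}$, so the bound persists for small $x$ with the constant $c/2$.

\section{Proof of Theorem~\ref{T1}}\label{S3}

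\begin{lemma}\label{LC1}
Under the hypotheses of Theorem~\ref{T1} one can choose $\lambda$ so that (\ref{coer}) holds with $\gamma=1$.
\end{lemma}

\pf We start from the identity $\|{\mathcal P}v\|^2=\|{\mathcal P}^*v\|^2+([{\mathcal P}^*,{\mathcal P}]v,v)$. If $h\le1$ and $\lambda h\le1$, it gives
\[
\|P_\tau v\|^2\ge h^{-1}\|{\mathcal P}v\|^2\ge\lambda\|{\mathcal P}^*v\|^2+h^{-1}([{\mathcal P}^*,{\mathcal P}]v,v).
\]
It is therefore sufficient to apply (G) to the operator
\[
{\mathcal A}={\mathcal E}-1+\lambda{\mathcal P}{\mathcal P}^*+h^{-1}[{\mathcal P}^*,{\mathcal P}],
\]
which has order $2m$ since $m\ge\mu$. The last term has order at most $2\mu-1$, and its principal symbol is
\[
\frac1i\{\overline{p_\psi},p_\psi\}=2\im\sum_j\overline{p_{\xi_j}}\,p_{x_j}+2\sum_{j,l}\psi_{x_jx_l}\,\overline{p_{\xi_j}}\,p_{\xi_l},
\]
where the derivatives of $p$ are evaluated at $(x,\xi+i\nabla\psi(x))$. By (\ref{psi}),
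\[
\nabla\psi(0)=\nu,\qquad\psi''(0)=\varphi''(0)-4I+2\lambda\,\nu\otimes\nu .
\]
Consequently $\re{\mathfrak a}(0,\xi)={\mathfrak a}_0(\xi)+\lambda{\mathfrak a}_1(\xi)$, where the polynomials
\[
{\mathfrak a}_0(\xi)=e(0,\xi)+O(\langle\xi\rangle^{2m-1}),\qquad
{\mathfrak a}_1(\xi)=|p(0,\xi+i\nu)|^2+4|\nu\cdot p_\xi(0,\xi+i\nu)|^2
\]
do not depend on $\lambda$. If ${\mathfrak a}_1(\xi)=0$, then $z=i$ is a multiple root of $p(0,\xi+z\nu)$, which is excluded. Thus ${\mathfrak a}_1>0$ on $\R^N$. Outside a fixed ball we have ${\mathfrak a}_0\ge c\langle\xi\rangle^{2m}$, and on that ball ${\mathfrak a}_0+\lambda{\mathfrak a}_1\ge1$ if $\lambda$ is large. For such $\lambda$ the hypothesis of (G) is satisfied. \epf

\noindent{\bf Completion of the proof of Theorem~\ref{T1}.} We use (\ref{decay}) with $\gamma=1$ and $s=\kappa\tau^{1-2m}$. The set $\omega=\{x\in B_{r/2}\,;\ \psi(x)>-\kappa/2\}$ is a neighborhood of the origin, and
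\[
\|U(\kappa\tau^{1-2m})\|_{L^2(\omega)}\le C\tau^Le^{-\kappa\tau/2}\to0\qquad\mbox{as}\quad\tau\to\infty .
\]
On the other hand, $U(s)\to u$ in the sense of distributions as $s\to0$. Hence $u=0$ in $\omega$, contrary to $0\in\supp u$. \epf

\section{Proof of Theorem~\ref{T2}}\label{S4}

We need two known lemmas. The first is the global form of Tataru's theorem \cite{Ta95,LL}. We derive it from Corollary~\ref{C1} by John's sweeping argument \cite{Jo}, in order to have it for distributions and for complex lower order terms.

\begin{lemma}\label{LD}
Let $A$ be of Laplace type on $(M,g)$, and let $\omega\subset M$ be open. Suppose that a distribution $w$ solves $w_{tt}+Aw=0$ in $(-T,T)\times M$ and vanishes in $(-T,T)\times\omega$. Then $w=0$ in the set $\{|t|+\dist_g(x,\omega)<T\}$.
\end{lemma}

\pf Let $0<\delta=\dist_g(x_1,x_2)$, with $2\delta$ smaller than the injectivity radius at $x_1$, and let $T'\le T$. We claim that if $(-T',T')\times\{x_1\}$ does not meet $\supp w$, then neither does $(-T'+\delta,T'-\delta)\times\{x_2\}$.

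Fix $|t_0|<T'-\delta$. Choose $\delta'\in(\delta,2\delta)$ with $|t_0|+\delta'<T'$, and $0<\varepsilon<\delta'-\delta$. Set
\[
d(x)=\dist_g(x,x_1),\qquad\theta(t)=\delta'-\sqrt{(t-t_0)^2+\varepsilon^2},\qquad K=\{(t,x)\,;\ d(x)\le\theta(t)\}.
\]
The set $K$ is compact, lies in $\{|t|<T'\}$, and contains $(t_0,x_2)$. Suppose that $K\cap\supp w$ is not empty. On this compact set $0<d\le\theta$, so $d/\theta$ attains its minimum $\beta\in(0,1]$ at some point. Near that point the function $\varphi=\beta\theta(t)-d(x)$ is smooth, and $w=0$ for $\varphi>0$. Moreover $|\varphi_t|<1=|d_x\varphi|_g$, so the hypersurface $\varphi=0$ is non-characteristic. This contradicts Corollary~\ref{C1} for $\partial_t^2+A$ with $Q_1=D_t$, and the claim follows.

Now let $|t|+\dist_g(x,\omega)<T$. Join a point of $\omega$ to $x$ by a path of length less than $T-|t|$. Divide the path into short arcs and apply the claim to them one after another. \epf

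\begin{lemma}\label{LL}
Let $F$ be continuous on $[0,\infty)$ with $|F(t)|\le Ce^{Ct}$. If
\[
\int_0^\infty e^{-zt^2}F(t)\,dt=O(e^{-zT^2})\qquad\mbox{as}\quad z\to+\infty,
\]
then $F=0$ on $[0,T]$.
\end{lemma}

\pf The function $\Psi(z)=\int_0^Te^{z(T^2-t^2)}F(t)\,dt$ is entire, of exponential type, and bounded for $\re z\le0$. The corresponding integral over $[T,\infty)$ is bounded for real $z\ge1$, so by the hypothesis $\Psi$ is bounded on the positive half-axis. The Phragm\'en--Lindel\"of theorem, applied in the two right quadrants, shows that $\Psi$ is bounded, hence constant. It tends to zero as $z\to-\infty$, so $\Psi=0$. Thus $F$ is orthogonal on $[0,T]$ to all polynomials in $t^2$, and these are dense in $C[0,T]$. \epf

We return to the setting of Sections~\ref{S1} and~\ref{S2}, now with $m=1$ and $\lambda=0$. Multiplying $\varphi$ by a positive constant, we may assume that $e(0,\nu)=1$. The operator $E$ alone then gives (\ref{coer}) for every $\gamma<-1$. The non-characteristic condition gives slightly more.

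\begin{lemma}\label{LC2}
There is $\varepsilon\in(0,1)$ such that (\ref{coer}) holds with $\gamma=-1+\varepsilon$.
\end{lemma}

\pf The operator $\Lambda=\langle hD\rangle^{1-\mu}$ has norm at most one, so $\|P_\tau v\|\ge\|\Lambda{\mathcal P}v\|$. It is sufficient to apply (G) to the second order operator
\[
{\mathcal A}={\mathcal E}+1-\varepsilon+{\mathcal P}^*\Lambda^2{\mathcal P}.
\]
Since $\re e(0,\xi+i\nu)=e(0,\xi)-1$, we have
\[
\re{\mathfrak a}(0,\xi)=e(0,\xi)+\langle\xi\rangle^{2-2\mu}|p(0,\xi+i\nu)|^2-\varepsilon .
\]
The first term is at least $c|\xi|^2$. The second is nonnegative and equals $|p(0,\nu)|^2>0$ at $\xi=0$. Their sum is therefore at least $2\varepsilon\langle\xi\rangle^2$ if $\varepsilon$ is small. \epf

\noindent{\bf Completion of the proof of Theorem~\ref{T2}.} Let $g$ be the Riemannian metric on $\R^N$ with $|\xi|_g^2=e(x,\xi)$, so that $E$ is of Laplace type. The vector ${\bf n}=\frac12e_\xi(0,\nu)$ has unit length in $g(0)$, and $\nu\cdot{\bf n}=1$. For the point $x_1=\delta{\bf n}$ with small $\delta>0$ we have
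\[
\psi(x_1)=\delta+O(\delta^2),\qquad\dist_g(0,x_1)\le\delta+O(\delta^2).
\]
Let $r,\kappa$ be given by Proposition~\ref{PW} with $\gamma=-1+\varepsilon$. We fix $\delta\le2\kappa$ so small that
\begin{equation}\label{x1}
x_1\in\omega:=\{x\in B_{r/2}\,;\ \psi(x)>(1-\varepsilon/8)\delta\},\qquad
\dist_g(0,x_1)<T:=\delta\sqrt{1+\varepsilon/2}.
\end{equation}
For small $s$ the value $\tau=\delta/(2s)$ is admissible in (\ref{decay}). With this value
\[
-\Big(1-\frac\varepsilon8\Big)\delta\tau+(1-\varepsilon)\tau^2s=-\Big(1+\frac{3\varepsilon}4\Big)\frac{\delta^2}{4s}.
\]
Absorbing the factor $\tau^L$, we obtain
\begin{equation}\label{gauss}
\|U(s)\|_{L^2(\omega)}\le Ce^{-T^2/(4s)}\qquad\mbox{for small }s>0 .
\end{equation}

Let $w\in C(\R;H^{-\ell})$ be the solution of the Cauchy problem
\[
w_{tt}+Ew=0,\qquad w(0)=u,\qquad w_t(0)=0 .
\]
It is even in $t$, and the energy estimate gives $\|w(t)\|_{H^{-\ell}}+\|w_t(t)\|_{H^{-\ell-1}}\le Ce^{C|t|}$. Kannai's formula \cite{Ka} reads
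\begin{equation}\label{kannai}
U(s)=\frac1{\sqrt{\pi s}}\int_0^\infty e^{-t^2/(4s)}\,w(t)\,dt .
\end{equation}
Indeed, two integrations by parts show that the right-hand side is annihilated by $\partial_s+E$, and it tends to $u$ as $s\to0$.

Pair (\ref{kannai}) with $\chi\in C_0^\infty(\omega)$. In view of (\ref{gauss}), Lemma~\ref{LL} applies to $F(t)=\langle w(t),\chi\rangle$ with $z=1/(4s)$. Hence $w=0$ in $(-T,T)\times\omega$. By (\ref{x1}) and Lemma~\ref{LD}, $w$ vanishes near the point $t=0$, $x=0$. Since $w$ is continuous in $t$, the distribution $u=w(0)$ vanishes near the origin, contrary to $0\in\supp u$. \epf

\section{Application to Warped Products and St\"ackel Operators}\label{S5}

\noindent{\bf Proof of Corollary~\ref{C2}.} (i) The operator commutes with every $A_j$. If the principal symbols of all the $A_j$ vanish at a real covector $(\xi_t,\xi)$, then $\xi=0$, and there $p=-\xi_t^2$. Thus (\ref{joint}) holds and Corollary~\ref{C1} applies.

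(ii) The operator commutes with $-\Delta_y+A_1+\dots+A_k$, and Theorem~\ref{T2} applies.

(iii) The operators $H_1,\dots,H_k$ commute with one another. This is classical, and we recall the computation. We have $A_j=\sum_l\Phi_{jl}H_l$. If $i\ne j$, then $A_i$ commutes with $A_j$ and with the functions $\Phi_{jl}$. Hence
\[
A_iA_j=\sum_{l,l'}\Phi_{il}\Phi_{jl'}H_lH_{l'},\qquad
0=[A_i,A_j]=\sum_{l,l'}\Phi_{il}\Phi_{jl'}[H_l,H_{l'}] .
\]
For $i=j$ the last sum vanishes by antisymmetry. As $\Phi$ is invertible, all the commutators $[H_l,H_{l'}]$ vanish. The principal symbols of the $H_l$ are real. Their common real zeros are those of the principal symbols of the $A_j$, that is, $\xi=0$ only. Corollary~\ref{C1} applies to each $H_i$, with the remaining $H_l$ as symmetries. \epf

\section{Equations with Rough Dependence on Time}\label{S6}

We transform a solution of (\ref{rough}) into a solution of the static wave equation by an integral operator acting in time only. The use of an auxiliary wave equation for an equation with separated variables goes back to \'Asgeirsson \cite{As}.

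Let $H$ be the self-adjoint semibounded operator in $L^2(I,\sigma\,dt)$ defined by the form $\int_I(\rho|f'|^2-V|f|^2)\,dt$ on $H_0^1(I)$. For $f\in H^1_0(I)$ we set $K(s,\cdot)=\cos(s\sqrt H)f$. Then
\[
K\in C(\R;H_0^1(I))\cap C^1(\R;L^2(I)),\qquad\sigma K_{ss}=(\rho K_t)_t+VK .
\]
The next lemma is the usual finite speed of propagation.

\begin{lemma}\label{LF}
If $f$ is supported in $\{|\eta(t)-\eta_0|\le\varepsilon\}$, then $K(s,\cdot)$ is supported in $\{|\eta(t)-\eta_0|\le\varepsilon+|s|\}$.
\end{lemma}

\pf For $\lambda\in\R$ consider the weighted energy
\[
Y(s)=\int_Ie^{\lambda\eta}\big(\sigma|K_s|^2+\rho|K_t|^2+\sigma|K|^2\big)\,dt .
\]
If $f$ belongs to the domain of $H$, integration by parts gives
\[
Y'(s)=2\re\int_Ie^{\lambda\eta}\big(-\lambda\eta'\rho K_t+(V+\sigma)K\big)\overline{K_s}\,dt .
\]
Since $\eta'\rho=\sqrt{\rho\sigma}$, we get $|Y'|\le(|\lambda|+C)Y$ with $C$ independent of $\lambda$. Hence $Y(s)\le e^{(|\lambda|+C)|s|}Y(0)$. By density this inequality holds for all $f\in H_0^1(I)$. For $f$ as in the lemma and $\lambda>0$ it implies that the integrals
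\[
\int_Ie^{\lambda(\pm(\eta-\eta_0)-\varepsilon-|s|)}\,\sigma|K(s,t)|^2\,dt
\]
stay bounded as $\lambda\to\infty$. This proves the assertion. \epf

\noindent{\bf Proof of Theorem~\ref{T3}.} Fix $t_0\in I$, and put
\[
\eta_0=\eta(t_0),\qquad T=\min\{\eta_0-\eta(t_1),\ \eta(t_2)-\eta_0\},\qquad J=\{t\,;\ |\eta(t)-\eta_0|<\varepsilon\},
\]
where $0<\varepsilon<T$. Let $f\in C_0^\infty(J)$. By Lemma~\ref{LF}, for $|s|<T-\varepsilon$ the function $K(s,\cdot)$ has compact support in $I$, locally uniformly in $s$. We can therefore define
\[
w(s,x)=\int_IK(s,t)\,u(t,x)\,\sigma(t)\,dt,\qquad|s|<T-\varepsilon .
\]
This is a continuous function of $s$ with values in $L^2_{loc}(M)$, and it vanishes for $x\in\omega$.

Let $\chi\in C_0^\infty(M)$ and $u_\chi(t)=\langle u(t),\chi\rangle\in H^1_{loc}(I)$. Denote the transpose of $A$ by ${}^t\!A$. We use first the weak form of the equation for $K$, and then that of (\ref{rough}) with the test function $K(s,t)\chi(x)$:
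\[
\frac{d^2}{ds^2}\langle w,\chi\rangle=\int_I\big(-\rho K_tu_\chi'+VKu_\chi\big)\,dt
=-\int_I\sigma K\,\langle u(t),{}^t\!A\chi\rangle\,dt=-\langle Aw,\chi\rangle .
\]
Thus $w_{ss}+Aw=0$. By Lemma~\ref{LD}, $w(0,x)=\int_Jf u\,\sigma\,dt$ vanishes for $\dist_g(x,\omega)<T-\varepsilon$. Since $f$ is arbitrary, $u=0$ almost everywhere in $J\times\{\dist_g(x,\omega)<T-\varepsilon\}$. As $t_0$ and $\varepsilon$ vary, these open sets cover the double cone. \epf

Liao, L\"u and Zhang \cite[Remark~2.2]{LLZ} leave open the description of the sets from which a wave equation with a given time-dependent potential is observable. For potentials of the form in (\ref{sep}), a classical transformation operator reduces this question to the static one.

\begin{proposition}
Let $M$ be compact, with or without boundary, and let $A=-\Delta_g+V_1(x)$ with the Dirichlet condition, where $V_1$ is real and bounded. Let $V_0\in C(\R)$. Suppose that $u$ and $w$ solve
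\[
u_{tt}+Au+V_0(t)u=0,\qquad w_{tt}+Aw=0
\]
with the same data in $L^2\times H^{-1}$ at $t=0$. Then for every measurable $\omega\subset M$ and every $T>0$,
\[
C^{-1}\|w\|_{L^2((-T,T)\times\omega)}\le\|u\|_{L^2((-T,T)\times\omega)}\le C\|w\|_{L^2((-T,T)\times\omega)},
\]
where $C$ depends only on $T$ and $V_0$.
\end{proposition}

\pf By \cite[Sec.~1.2]{Ma} there is a continuous kernel $K_0$ with the following property. For every $z\in{\mathbb C}$ the operator
\[
{\mathcal T}y(t)=y(t)+\int_{-t}^tK_0(t,s)\,y(s)\,ds
\]
maps $e^{izt}$ to the solution of $y''+(z^2+V_0)y=0$ with the same Cauchy data at $t=0$. By linearity, and by continuity at $z=0$, the same is true of every solution of $y''+z^2y=0$. Expanding in eigenfunctions of $A$, we find that $u={\mathcal T}w$. The integral operator is of Volterra type with respect to $|t|$, so its Neumann series converges and ${\mathcal T}$ is invertible on $L^2(-T,T)$. Since ${\mathcal T}$ acts in $t$ only, it remains to integrate over $x\in\omega$. \epf

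In particular, the two equations are observable from the same sets and in the same time. Whenever the geometric control theorem of Bardos, Lebeau and Rauch \cite{BLR} gives interior observability for the static equation, it gives it for every continuous $V_0(t)$ as well.

\end{document}
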